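\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\sHom}{\mathcal{H}om}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{notation}[thm]{Notation}

\title[Nef anti-canonical divisors in positive characteristic]{Nef anti-canonical divisors and rational chain connectedness in positive characteristic}
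\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the Ejiri--Gongyo inequality to positive characteristic. For a projective strongly $F$-regular pair with nef anti-log canonical divisor, restriction to a general fibre of the maximal rationally chain connected fibration does not decrease the Iitaka--Kodaira dimension of this divisor, and preserves its numerical dimension. Nothing is assumed about the fibres or the base. In particular, strongly $F$-regular weak log Fano pairs are rationally chain connected in every dimension and every positive characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Positivity of the anti-canonical class forces a variety to contain many rational curves. Campana~\cite{Cam92} and Koll\'ar--Miyaoka--Mori~\cite{KMM92} proved that smooth Fano varieties are rationally chain connected in any characteristic. In characteristic zero, Zhang~\cite{Zha06} and Hacon--M\textsuperscript{c}Kernan~\cite{HM07} extended this to klt pairs $(X,\Delta)$ with $L=-(K_X+\Delta)$ nef and big. When $L$ is only nef, Ejiri--Gongyo~\cite[Theorem~1.1]{EG19} showed that $\kappa(X,L)\le\kappa(F,L|_F)$ for a general fibre $F$ of the maximal rationally chain connected fibration, which answers a question of Hacon--M\textsuperscript{c}Kernan. Campana--Cao--Matsumura~\cite{CCM21} then obtained the equality of the numerical dimensions (see also~\cite{EIM}). Over $\mathbb C$, these results are now part of a structure theory that also covers K\"ahler pairs~\cite{MW,MWWZ}.

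In positive characteristic, there are inequalities for fibrations with mildly singular closed fibres or of small dimension (\cite[Theorem~1.2]{EG19}, \cite{Ben,BBC}), as well as structure results such as \cite{EP,FZ}. The maximal rationally chain connected fibration presents two further difficulties. Its general fibre need not inherit the mild singularities of $X$, and its base can be uniruled (Example~\ref{eg:uniruled}), in contrast to the theorem of Graber--Harris--Starr~\cite{GHS03}. Our main result is that the inequality nevertheless holds. As in~\cite{EG19}, strong $F$-regularity takes the place of the klt condition.

\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a projective strongly $F$-regular pair over an algebraically closed field of characteristic $p>0$ such that $L=-(K_X+\Delta)$ is nef. Let $X\dashrightarrow W$ be the maximal rationally chain connected fibration, and let $F$ be a general fibre with its reduced structure. Then
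$$\kappa(X,L)\le\kappa(F,L|_F)\qquad\text{and}\qquad\nu(X,L)=\nu(F,L|_F).$$
In particular,
\begin{equation}\label{eq:HM}
\kappa(X,L)\le\nu(X,L)\le\dim X-\dim W.
\end{equation}
\end{thm}

Strong $F$-regularity is needed only along the generic fibre (Theorem~\ref{thm:general}), but it cannot be weakened to sharp $F$-purity (Example~\ref{eg:pure}). We also obtain analogues of the theorems of Zhang and Hacon--M\textsuperscript{c}Kernan.

\begin{cor}\label{cor:rcc}
Let $(X,\Delta)$ be a projective pair over an algebraically closed field of characteristic $p>0$. Then $X$ is rationally chain connected in each of the following cases:
\begin{enumerate}
\item $(X,\Delta)$ is strongly $F$-regular and $-(K_X+\Delta)$ is nef and big;
\item $(X,\Delta)$ is sharply $F$-pure and $-(K_X+\Delta)$ is ample.
\end{enumerate}
\end{cor}

By~\cite{SS10}, case (1) includes all projective globally $F$-regular varieties. Rational chain connectedness was known for globally $F$-regular threefolds with $p\ge11$~\cite{GLP15} and for threefolds of Fano type with $p>5$~\cite{GNT19}. To our knowledge, (1) is new in dimension at least four even for smooth $X$ and $\Delta=0$.

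The first inequality of Theorem~\ref{thm:main} comes from the following injectivity theorem, modelled on \cite[Theorem~1.2]{EG19}. The canonical class of the base does not appear in it.

\begin{thm}\label{thm:inj}
Let $(X,\Delta)$ and $L$ be as in Theorem~\ref{thm:main}, over an uncountable field. Let $f:X\dashrightarrow W$ be an almost holomorphic map such that every rational curve meeting a very general fibre is contained in that fibre. Then, for a very general fibre $F$ with its reduced structure, the restriction map
$$H^0(X,mL)\to H^0(F,mL|_F)$$
is injective for all $m>0$ such that $mL$ is Cartier.
\end{thm}

The proof does not use the weak positivity theorem. Fix an ample divisor $A$ and a curve in $W$, and consider the curves $C$ in $X$ lying over it whose normalised $A$-degree is almost minimal. Theorem~\ref{thm:key} says that neither $L$ nor any nonzero ideal sheaf can be positive along such curves in the limit. For smooth $X$ and $\Delta=0$, the assertion about $L$ is the relative bend-and-break argument of~\cite{Cam92,KMM92}. In general, $C$ may lie in the singular locus or in the boundary, and we proceed in three steps.

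First, we pass to a component $Z$ of a minimal closed set cut out by an ideal that is positive along $C$. Lifting by Frobenius, as in Keel's work~\cite{Kee99}, shows that no nonzero ideal of $Z$ is positive along $C$. Second, we produce anti-pluricanonical sections on $Z$ by a form of Schwede's $F$-adjunction~\cite{Sch09}; for a related use of $F$-thresholds, see~\cite{CTX15}. Third, we produce pluricanonical sections on $Z$ by combining the Miyaoka--Mori estimate~\cite{MM86} with the duality theorem of~\cite{BDPP13} on a product of projective bundles. The products of these two kinds of sections generate an ideal of $Z$, and its non-positivity is the required inequality.

\begin{notation}
We work over an algebraically closed field $k$ of characteristic $p>0$. We write $\Fr$ for the absolute Frobenius morphism, and $q=p^e$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier; the index may be divisible by $p$. Curves denoted by $C$, $C'$, $C_0$ or $T$ are smooth, connected and projective. We often omit pull-backs of divisors from the notation. For a nef divisor $L$ on a projective variety $V$, the numerical dimension $\nu(V,L)$ is the largest $j$ with $L^j\cdot A^{\dim V-j}>0$, where $A$ is ample. On a non-normal variety, $\kappa$ is computed on the normalisation.
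\end{notation}

\section{Preliminaries}

This section collects the facts about Frobenius maps and slopes that we need.

\subsection{Singularities of pairs}

\begin{defn}
Let $(X,\Delta)$ be a pair with $X$ affine. It is \emph{strongly $F$-regular} if for every nonzero regular function $g$ there are $e>0$ and an $\cO_X$-linear map
$$\varphi:\Fr^e_*\cO_X(\lceil(q-1)\Delta\rceil)\to\cO_X$$
with $\varphi(g)=1$. It is \emph{sharply $F$-pure} if this holds for $g=1$. A general pair has these properties if they hold on an affine open cover.
\end{defn}

Put $L=-(K_X+\Delta)$ and $\cL_e=\cO_X(\lfloor(q-1)L\rfloor)$. Duality identifies the sheaf of maps $\varphi$ as above with $\Fr^e_*\cL_e$, and evaluation at $1$ defines the trace map $\Tr^e:\Fr^e_*\cL_e\to\cO_X$. For a subsheaf $\cM\subseteq\cL_e$, we denote the image of $\Fr^e_*\cM$ by $\Tr^e(\cM)$.

\begin{lem}\label{lem:delta}
Let $\fb\subseteq\cO_X$ be a nonzero ideal. Suppose that $(X,\Delta)$ is strongly $F$-regular, or that it is sharply $F$-pure and $\fb=\cO_X$. Then there is $\delta>0$ with the following property: for each scheme point $\zeta\in X$, the ideal $\Tr^e(\fb^{\lfloor\delta(q-1)\rfloor}\cL_e)$ is the unit ideal at $\zeta$ for infinitely many $e$.
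\end{lem}

\begin{proof}
By quasi-compactness we may assume that $X$ is affine. Choose $0\ne g\in\fb$, $q_0=p^{e_0}$ and $\varphi$ with $\varphi(g)=1$. For $q=q_0^i$, the $i$-th iterate of $\varphi$ maps $\cO_X(\lceil(q-1)\Delta\rceil)$ into $\cO_X$ and sends $g^{(q-1)/(q_0-1)}$ to $1$. So any $\delta\le1/(q_0-1)$ works.
\end{proof}

The next lemma is well known.

\begin{lem}\label{lem:normal}
Let $\pi:Z\to Z_0$ be the normalisation of a variety. There is an injection
$$\sHom(\Fr^e_*\cO_{Z_0},\cO_{Z_0})\to\pi_*\cO_Z((1-q)K_Z),$$
which is $\cO_{Z_0}$-linear when functions act on the source by premultiplication.
\end{lem}

\begin{proof}
Locally, let $R\subseteq\bar R$ be the normalisation and $\fc$ its conductor. Extend $\varphi:\Fr^e_*R\to R$ to the function field. For $c\in\fc$ and $x\in\bar R$ we have $x\varphi(c)=\varphi(x^qc)\in R$, so $\varphi(\fc)\subseteq\fc$. Hence $c\varphi(x)=\varphi(c^qx)\in\fc$. Thus $\varphi(x)\fc\subseteq\fc$, and $\varphi(x)\in\bar R$. Now apply duality on $Z$.
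\end{proof}

\subsection{Minimal slopes on curves}

\begin{defn}
For a coherent sheaf $\cV$ on a curve $C$, set
$$\ell(\cV)=\inf\frac{\deg Q}{\deg h},$$
where $h:C'\to C$ runs over finite covers and $Q$ over line bundles on $C'$ that admit a nonzero map $h^*\cV\to Q$.
\end{defn}

This is the usual asymptotic minimal slope of $\cV$ modulo torsion. It equals $+\infty$ if $\cV$ is torsion, and it is a real number otherwise.

We write $\Gamma^a\cV$ for the $a$-th divided power of a coherent sheaf. This functor commutes with pull-back and preserves surjections. If $\cV$ is locally free, then $\Gamma^a\cV$ is dual to $\operatorname{Sym}^a(\cV^\vee)$.

\begin{lem}\label{lem:slope}
The following hold for coherent sheaves on $C$.
\begin{enumerate}
\item If $\cV\to\cW$ is generically surjective, then $\ell(\cW)\ge\ell(\cV)$.
\item If $\cV'\to\cV\to\cV''\to0$ is exact, then $\ell(\cV)\ge\min\{\ell(\cV'),\ell(\cV'')\}$.
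\item For a line bundle $M$ we have $\ell(M)=\deg M$ and $\ell(\cV\otimes M)=\ell(\cV)+\deg M$. Moreover, $\ell(\Fr^*\cV)=p\,\ell(\cV)$.
\item $\ell(\cV\otimes\cW)\ge\ell(\cV)+\ell(\cW)$, and $\ell(\Gamma^a\cV)\ge a\,\ell(\cV)$ for $a>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Any two finite covers are dominated by a third, so $\ell(h^*\cV)=\deg h\cdot\ell(\cV)$. Assertions (1)--(3) follow from this and the definition.

For (4) we may assume that $\cV$ and $\cW$ are nonzero vector bundles. Let $t<\ell(\cV)$ be rational. Choose a cover $h$ and a line bundle $M$ of degree $t\deg h$. Then $h^*\cV\otimes M^{-1}$ is ample. A high Frobenius pull-back of an ample bundle on a curve is globally generated \cite[Proposition~7.3]{Har66}. After enlarging the cover, $h^*\cV$ is therefore a quotient of a sum of copies of $M$. Do the same for $\cW$ on a common cover, and apply (1) and (2).
\end{proof}

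We use this lemma freely. In particular, on pulling back to a curve, $\ell$ is superadditive for products of ideals and for the product of an ideal with a sheaf.

\section{A substitute for the weak positivity theorem}\label{sec:key}

In this section we bound the anti-canonical degree of a curve in terms of how far it is from having minimal degree over its image in the base. No positivity of $L$ is assumed.

\begin{notation}\label{not:main}
Let $k$ be uncountable. Let $(X,\Delta)$ be a projective pair of dimension $n$, put $L=-(K_X+\Delta)$, and fix a very ample divisor $A$. Let $f:X\dashrightarrow W$ be almost holomorphic, that is, $f$ restricts to a proper surjective morphism $X^\circ\to W^\circ$ of dense open subsets. We shrink these so that $W^\circ$ is smooth and $f$ is flat over it, and we write $X_w$ for the scheme-theoretic fibre over $w\in W^\circ$. We assume:
\begin{itemize}
\item[$(\star)$] There is a countable union $\Sigma$ of proper closed subsets of $W^\circ$ such that, for every closed point $w\in W^\circ\setminus\Sigma$, each rational curve of $X$ meeting $X_w$ lies in $X_w$.
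\end{itemize}
We call these fibres \emph{good}. A \emph{test curve} is a non-constant morphism $\gamma:C\to X$ whose image meets a good fibre.

For a test curve $\gamma$, let $X_\gamma\subseteq X\times C$ be the scheme-theoretic closure of $X^\circ\times_{W^\circ}\operatorname{Spec}k(C)$. It is flat over $C$ and contains the graph of $\gamma$. Its fibre over $c$ is $X_{f(\gamma(c))}$ whenever $\gamma(c)\in X^\circ$. Let $\Phi$ be the class of a fibre of $X_\gamma\to C$, and set
$$\tau(\gamma)=\max\{t\in\mathbb R\mid A-t\Phi\text{ is nef on }X_\gamma\},\qquad \eta(\gamma)=A\cdot C-\tau(\gamma).$$
Equivalently, $\tau(\gamma)$ is the infimum of $A\cdot C'/\deg(C'/C)$ over the curves $C'\to X_\gamma$ that dominate $C$. In particular, $0\le\tau(\gamma)\le A\cdot C$.
\end{notation}

\begin{thm}\label{thm:key}
We use Notation~\ref{not:main}.
\begin{enumerate}
\item If $(X,\Delta)$ is sharply $F$-pure on $X^\circ$, then $L\cdot C\le2n\,\eta(\gamma)$ for every test curve $\gamma:C\to X$.
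\item If $(X,\Delta)$ is strongly $F$-regular on $X^\circ$ and $\fb\subseteq\cO_X$ is a nonzero ideal, then there is $\delta>0$ such that every test curve $\gamma:C\to X$ satisfies
$$L\cdot C+\delta\,\ell(\gamma^*\fb)\le2n\,\eta(\gamma).$$
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:minimal}
The theorem will be applied to the following curves. Let $\gamma_0:C_0\to X$ be a test curve not contained in a fibre, and let $\e>0$. There is a morphism $(\gamma,h):C\to X_{\gamma_0}$, with $h$ finite of degree $d$, such that
$$d\,\tau(\gamma_0)\le A\cdot C\le d(\tau(\gamma_0)+\e).$$
Over $\gamma_0^{-1}(X^\circ)$ we have $f\gamma=f\gamma_0h$. Hence $\gamma$ is a test curve and $X_\gamma=X_{\gamma_0}\times_{C_0}C$. It follows that $\tau(\gamma)=d\,\tau(\gamma_0)$ and $\eta(\gamma)\le d\e$.
\end{rem}

We first express $\tau$ through sheaves on $X$. Embed $X\subseteq\mathbb P^N$ by $A$ and put $U_m=H^0(\mathbb P^N,\cO(m))$. There is $m_0$ such that, for $m\ge m_0$, the sheaf $f_*\cO_{X^\circ}(mA)$ is a locally free quotient of $U_m\otimes\cO_{W^\circ}$ and commutes with base change. Extend its pull-back to $X^\circ$ to a coherent quotient $\cE_m$ of $U_m\otimes\cO_X$.

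\begin{lem}\label{lem:tau}
For every test curve $\gamma$, we have $\tau(\gamma)=\sup_{m\ge m_0}\ell(\gamma^*\cE_m)/m$.
\end{lem}

\begin{proof}
Let $g:X_\gamma\to C$ be the projection. Modulo torsion, $\gamma^*\cE_m$ is the image of $U_m\otimes\cO_C\to g_*\cO_{X_\gamma}(mA)$, since both are torsion-free quotients of $U_m\otimes\cO_C$ and they agree generically. For a curve $C'\to X_\gamma$ dominating $C$, the pull-back of this image surjects onto $\cO_{C'}(mA)$. Thus $\ell(\gamma^*\cE_m)\le m\,\tau(\gamma)$.

Conversely, let $t$ be rational with $-1<t<\tau(\gamma)$. Then $A-t\Phi$ is ample, as it lies between the ample class $A+\Phi$ and the nef class $A-\tau(\gamma)\Phi$. Fix $c\in C$. For large and divisible $m$, Serre vanishing shows that the image above is all of $g_*\cO_{X_\gamma}(mA)$, and that its twist by $\cO_C(-mtc)$ is globally generated at $c$. Hence $\ell(\gamma^*\cE_m)\ge mt$.
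\end{proof}

Condition $(\star)$ enters only through the next lemma. The degree of a coherent sheaf on a curve includes the length of its torsion.

\begin{lem}\label{lem:bb}
Let $\pi:Z\to X$ be the normalisation of a subvariety. Let $\gamma:C\to Z$ be a morphism whose image meets the smooth locus of $Z$ and such that $\pi\gamma$ is a test curve. Then
$$-\deg\gamma^*\Omega_Z\le2n\,\eta(\pi\gamma).$$
\end{lem}

\begin{proof}
Write $\eta=\eta(\pi\gamma)$ and $\tau=\tau(\pi\gamma)$, and put $b=\lfloor2\eta\rfloor+1$. Choose distinct points $c_1,\dots,c_b\in C$ such that $\pi\gamma(c_1)$ lies in a good fibre $X_w$. We claim that
\begin{equation}\label{eq:hom}
\dim_{[\gamma]}\operatorname{Hom}(C,Z)\le b\dim Z.
\end{equation}

Otherwise $\gamma$ belongs to a non-constant one-parameter family of morphisms with fixed values at $c_1,\dots,c_b$. This gives a rational map $C\times T\dashrightarrow Z$. Resolve it by point blow-ups $\sigma:S\to C\times T$, and let $u:S\to X$ be the resulting morphism.

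The fibre of $S\to C$ over $c_1$ is connected. It consists of rational curves and the strict transform of $\{c_1\}\times T$, which is contracted to a point of $X_w$. By $(\star)$, the whole fibre is mapped into $X_w$. The nearby fibres are then mapped by $fu$ into an affine neighbourhood of $w$, so they are contracted by $fu$. Hence $S\to X\times C$ factors through $X_{\pi\gamma}$, and $M=u^*A-\tau\Phi$ is nef on $S$.

Write $M\equiv\sigma^*G-\sum_ja_jE_j$, where the $E_j$ are the total transforms of the exceptional curves. The numbers $a_j=u^*A\cdot E_j$ are non-negative integers. We have $G\cdot(C\times\{t\})=\eta$. The number $a=G\cdot(\{c\}\times T)$ is positive, since the family is non-constant and $\pi$ is finite. As $M$ has degree zero on the strict transform of $\{c_i\}\times T$, the sum of the $a_j$ with $E_j$ lying over $c_i$ is at least $a$. The Hodge index theorem gives $G^2\le2a\eta$, and therefore
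$$0\le M^2=G^2-\sum_ja_j^2\le2a\eta-\sum_ja_j\le a(2\eta-b)<0.$$
This contradiction proves \eqref{eq:hom}.

Since $\gamma(C)$ meets the smooth locus, \cite[Theorem~I.2.16]{Kol96} bounds the left-hand side of \eqref{eq:hom} from below by
\begin{multline*}
\dim\operatorname{Hom}(\gamma^*\Omega_Z,\cO_C)-\dim\operatorname{Ext}^1(\gamma^*\Omega_Z,\cO_C)\\
=-\deg\gamma^*\Omega_Z+(1-g(C))\dim Z.
\end{multline*}
Thus $-\deg\gamma^*\Omega_Z\le2n\eta+n(g(C)+1)$. Now precompose $\gamma$ with the $k$-linear Frobenius morphism of degree $q$. This multiplies $\deg\gamma^*\Omega_Z$ and $\eta$ by $q$ and preserves the genus. Letting $q\to\infty$ proves the lemma.
\end{proof}

We next convert this numerical estimate into sections.

\begin{prop}\label{prop:sections}
Let $\pi:Z\to X$ be the normalisation of a subvariety that contains the image of a test curve. Let $m\ge m_0$ and let $\e>0$ be rational. Then there are positive integers $a,s$, such that $j=asm/(2n)$ and $j\e$ are integers, and a nonzero $\cO_X$-linear map
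$$(\Gamma^a\cE_m)^{\otimes s}\to\pi_*\cO_Z\bigl(j(K_Z+(2n+\e)A)\bigr).$$
\end{prop}

\begin{proof}
Embed $Z$ in a projective space $\mathbb P$, with ideal $J$. Choose a projective birational morphism $\mu:Z'\to Z$, with $Z'$ normal, such that the pull-backs of $\cE_m$ and $J/J^2$ are locally free modulo torsion. Call these vector bundles $E$ and $N$. The bundle $E$ is globally generated; let $r$ be its rank.

The Cartier divisor class $K'=K_{\mathbb P}-c_1(N)$ agrees with $K_Z$ over the smooth locus of $Z$. If $\gamma:C\to Z'\to Z$ meets that locus, then
$$0\to N|_C\to\Omega_{\mathbb P}|_C\to\gamma^*\Omega_Z\to0$$
is exact, so $K'\cdot C=\deg\gamma^*\Omega_Z$. Put $D=\frac m{2n}(K'+2nA)$. If moreover $\pi\gamma$ is a test curve, then Lemmas~\ref{lem:tau} and~\ref{lem:bb} give
\begin{equation}\label{eq:curve}
\ell(E|_C)\le m\,\tau(\pi\gamma)\le D\cdot C.
\end{equation}

Choose an ample Cartier divisor $H$ on $Z'$ such that $H+D-\det E$ is nef. Choose an integer $b>0$ such that $bA-\mu_*H$ is linearly equivalent to an effective divisor. Set $\theta=m\e/(4nb)$ and take an integer $s\ge\max\{r,r/\theta\}$. Let $P\to Z'$ be the $s$-fold fibre product of the bundle of lines in $E$, with tautological line subbundles $S_1,\dots,S_s$ of the pull-back of $E$. The divisor
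$$\Theta=\sum_{i=1}^s(D+\theta H-S_i)$$
is ample over $Z'$.

We claim that $\Theta$ is pseudo-effective. The pseudo-effective cone is dual to the cone of movable curves, by \cite{BDPP13} and, in arbitrary characteristic, \cite[Theorem~2.22]{FL17}. So it suffices to show $\Theta\cdot C\ge0$ for curves $C\to P$ through a very general point. We may assume that $C$ is not contracted in $Z'$. Since $\pi(Z)$ meets a good fibre, its very general point lies in a good fibre, and \eqref{eq:curve} applies to $C$.

Any $r$ of the $S_i$ generate $E$ at the generic point of $C$. By \eqref{eq:curve} and Lemma~\ref{lem:slope}, at most $r-1$ indices satisfy $S_i\cdot C>D\cdot C$. For every index, $E/S_i$ is globally generated, so
$$(D-S_i)\cdot C\ge(D-\det E)\cdot C\ge-H\cdot C.$$
Thus $\Theta\cdot C\ge(s\theta-r+1)H\cdot C\ge0$, which proves the claim.

Since $\Theta$ is pseudo-effective and ample over $Z'$, the divisor $\Theta+s\theta H$ is big. For sufficiently large and divisible $a$, its $a$-th multiple has a nonzero section. On $Z'$ this is a nonzero map
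$$(\Gamma^aE)^{\otimes s}\to\cO_{Z'}(as(D+2\theta H)).$$
Restrict it to the open subset of the smooth locus of $Z$ over which $\mu$ is an isomorphism. As $2as\theta b=j\e$, we obtain the required map on this subset. The complement has codimension at least two and the target is reflexive, so the map extends to $Z$.
\end{proof}

The subvariety to which we apply the proposition is supplied by the following lemma.

\begin{lem}\label{lem:ideal}
Let $\gamma:C\to X$ be a test curve. There are an ideal $\fa\subseteq\cO_X$ with $\ell(\gamma^*\fa)>0$, possibly zero, and an irreducible component $Z_0\supseteq\gamma(C)$ of $V(\fa)$ with the following property. If $\pi:Z\to Z_0$ is the normalisation, then every coherent sheaf $\cV$ on $X$ that admits a nonzero map $\cV\to\pi_*\cO_Z$ satisfies $\ell(\gamma^*\cV)\le0$.
\end{lem}

\begin{proof}
Call a coherent sheaf $\cV$ on $X$ \emph{positive} if $\ell(\gamma^*\cV)>0$. The zero ideal is positive. Choose a positive ideal $\fa$ whose zero set $Y$ is minimal, and give $Y$ its reduced structure. The map $\gamma^*\fa\to\cO_C$ vanishes by positivity, so some component $Z_0$ of $Y$ contains $\gamma(C)$.

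The ideal in $\cO_Y$ of the union of the other components injects into $\cO_{Z_0}$. Let $\fc$ be its product with the conductor of $Z\to Z_0$. Then $\fc$ is a nonzero ideal of $\pi_*\cO_Z$, and it is also an ideal of $\cO_Y$.

Suppose that $\cV$ is positive and has a nonzero map to $\pi_*\cO_Z$. For $i\gg0$ the sheaf $\cV^{\otimes i}\otimes\fc$ is positive. So is its image $\fa_1\subseteq\fc\subseteq\cO_Y$ under multiplication. The ideal $\fa_1$ is the unit ideal at the generic point of $Z_0$.

Choose $q$ such that $I_Y^{[q]}\subseteq\fa$, and let $\fa'/\fa$ be the image of
$$\Fr^{e*}\fa_1\to\Fr^{e*}\cO_Y=\cO_X/I_Y^{[q]}\to\cO_X/\fa,$$
where the Frobenius pull-backs are taken on $X$. Both $\fa$ and $\fa'/\fa$ are positive, so $\fa'$ is positive by Lemma~\ref{lem:slope}(2). But $V(\fa')$ is a closed subset of $Y$ that does not contain $Z_0$. This contradicts the minimality of $Y$.
\end{proof}

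\begin{proof}[Proof of Theorem~\ref{thm:key}]
In case (1), put $\fb=\cO_X$. In both cases, take $\delta$ from Lemma~\ref{lem:delta} applied on $X^\circ$. Fix a test curve $\gamma$, and abbreviate $\ell(\gamma^*\cV)$ to $\ell(\cV)$. Take $\fa$ and $\pi:Z\to Z_0$ from Lemma~\ref{lem:ideal}. Let $I$ be the ideal of $Z_0$ and $\zeta\in X^\circ$ its generic point. Fix $v_0>0$ such that $I^{v_0}\subseteq\fa$ at $\zeta$.

Put $\cM_e=\fb^{\lfloor\delta(q-1)\rfloor}\cL_e$, and consider the infinitely many $e$ with $\Tr^e(\cM_e)\not\subseteq I$. Let $u\ge0$ be the largest integer such that $\Tr^e(\fa^u\cM_e)\not\subseteq I$. It exists because high powers of $\fa$ lie in $I^{[q]}$. Next, let $v\ge0$ be the largest integer such that $\Tr^e(I^v\fa^u\cM_e)\not\subseteq I$. Containment in $I$ can be checked at $\zeta$, so $v<v_0$. The sheaf $\cN_e=I^v\fa^u\cM_e$ satisfies
$$\Tr^e(\cN_e)\not\subseteq I\qquad\text{and}\qquad\Tr^e(I\cN_e)\subseteq I.$$
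Thus a local section $x$ of $\cN_e$ defines a map $\Fr^e_*\cO_{Z_0}\to\cO_{Z_0}$ by $g\mapsto\Tr^e(gx)$, and these maps are not all zero. By Lemma~\ref{lem:normal}, we get a nonzero $\cO_X$-linear map
\begin{equation}\label{eq:anti}
\cN_e\to\pi_*\cO_Z((1-q)K_Z).
\end{equation}

Let $i_0L$ be Cartier, with $i_0>0$. Each $\cL_e$ is the tensor product of a power of $\cO_X(i_0L)$ with one of the finitely many sheaves $\cO_X(\lfloor iL\rfloor)$, $0\le i<i_0$. Since $\ell(\fa)>0$ and $v$ is bounded, there is a constant $B$, independent of $e$, such that
\begin{equation}\label{eq:N}
\ell(\cN_e)\ge(q-1)\bigl(L\cdot C+\delta\,\ell(\fb)\bigr)-B.
\end{equation}

Now fix $m\ge m_0$ and a rational $\e>0$, and take $a,s,j$ from Proposition~\ref{prop:sections}. Multiplying $q-1$ copies of the map given there with $j$ copies of \eqref{eq:anti} yields a nonzero map
$$(\Gamma^a\cE_m)^{\otimes s(q-1)}\otimes\cN_e^{\otimes j}\otimes\cO_X\bigl(-j(q-1)(2n+\e)A\bigr)\to\pi_*\cO_Z.$$
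By Lemma~\ref{lem:ideal}, its source has $\ell\le0$. Apply Lemma~\ref{lem:slope}(4) and divide by $j(q-1)$ to get
$$\frac{2n}m\,\ell(\cE_m)+\frac{\ell(\cN_e)}{q-1}\le(2n+\e)A\cdot C.$$
Using \eqref{eq:N} and letting $e\to\infty$ and then $\e\to0$, we find
$$L\cdot C+\delta\,\ell(\fb)\le2n\Bigl(A\cdot C-\frac{\ell(\cE_m)}m\Bigr).$$
This holds for all $m\ge m_0$, so Lemma~\ref{lem:tau} completes the proof.
\end{proof}

\section{Multiplicities of sections along fibres}

We keep Notation~\ref{not:main}. The goal of this section is a uniform bound for the vanishing order of sections along a general fibre. A bound of this kind is used in characteristic zero in~\cite{EIM}.

\begin{thm}\label{thm:mult}
Suppose that $\dim W>0$, that $(X,\Delta)$ is strongly $F$-regular on $X^\circ$, and that $L$ is nef. Put $c=n^{n-1}A^n$. Let $D$ be a Cartier divisor with $D\equiv xL+yA$, where $x,y\ge0$, and set $\cG=f_*\cO_{X^\circ}(D)$. Then, for every integer $j>2cy$, the map
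$$H^0(X,D)\to\cG/\fm_w^j\cG$$
is injective for general $w\in W^\circ$.
\end{thm}

The idea is that the sections with high multiplicity along varying fibres generate an ideal that is too positive on the curves of Remark~\ref{rem:minimal}.

\begin{proof}
\emph{Step 1: the ideal.} Over a dense open subset $W_1\subseteq W^\circ$, the spaces $\cG/\fm_w^j\cG$ are the fibres of a vector bundle of principal parts, and the maps in the statement have constant rank. Suppose that their kernels $K_w$ are nonzero. They form a vector bundle over $W_1$, whose total space $\mathcal K$ is irreducible.

Let $U\subseteq H^0(X,D)$ be the span of all the $K_w$, and let $\fb\ne0$ be its base ideal, so that $U$ generates $\fb(D)$. Let
$$\hat X=\operatorname{Proj}_X\bigoplus_{t\ge0}\fb^t(tD)$$
be the blow-up of $\fb$. Then $U$ generates $\cO_{\hat X}(1)$.

For each subvariety of $\hat X$, the points $(w,s)\in\mathcal K$ such that the section $s$ of $\cO_{\hat X}(1)$ vanishes on it form a proper closed subset. By choosing sections one at a time, we therefore find points $(w_0,s_0),\dots,(w_n,s_n)$ of $\mathcal K$ such that the $s_i$ have no common zero on $\hat X$. This is an open condition on $\mathcal K^{n+1}$. It implies that
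\begin{equation}\label{eq:reduction}
\fb^{t+1}((t+1)D)=\sum_{i=0}^ns_i\cdot\fb^t(tD)
\end{equation}
for all sufficiently large $t$.

\emph{Step 2: a curve of bounded degree.} Any $n+1$ distinct points impose independent conditions on $|nA|$. By Bertini's theorem, $n+1$ general points of $X$ lie on an irreducible complete intersection of $n-1$ members of $|nA|$. Take the point of $\mathcal K^{n+1}$ above to be very general. Then we may assume the following:
\begin{itemize}
\item the $w_i$ are distinct and the fibres $X_{w_i}$ are good;
\item $\cO_{X^\circ}/\fb$ is flat over a neighbourhood of each $w_i$;
\item there are a test curve $\gamma_0:C_0\to X$ with $A\cdot C_0\le c$ and points $c_i\in C_0$ with $\gamma_0(c_i)\in X_{w_i}$.
\end{itemize}
Flatness gives $\fb\cap\fm_{w_i}^j\cO_X=\fm_{w_i}^j\fb$ near $X_{w_i}$. Hence
\begin{equation}\label{eq:vanish}
s_i\in\fm_{w_i}^j\cdot\fb(D)\quad\text{near }X_{w_i}.
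\end{equation}
Fix $t>0$ such that \eqref{eq:reduction} holds from $t$ onwards. Let $\delta>0$ be given by Theorem~\ref{thm:key}(2) for the ideal $\fb^{2t}$.

\emph{Step 3: the contradiction.} For $\e>0$, choose $(\gamma,h):C\to X_{\gamma_0}$ with $\deg h=d$ as in Remark~\ref{rem:minimal}. Then $\eta(\gamma)\le d\e$ and $A\cdot C\le d(c+\e)$. Theorem~\ref{thm:key}(1) gives $0\le L\cdot C\le2nd\e$. Consequently,
$$D\cdot C\le d\bigl(2nx\e+y(c+\e)\bigr).$$

Let $\mathcal B_l$ be $\gamma^*(\fb^l(lD))$ modulo torsion. It is globally generated, so $\ell(\mathcal B_l)\ge0$. Since $f\gamma=f\gamma_0h$ near $h^{-1}(c_i)$, it follows from \eqref{eq:vanish} that $s_i$ defines a map $\cO_C(jh^*c_i)\to\mathcal B_1$. By \eqref{eq:reduction}, the multiplication map
$$\Bigl(\bigoplus_{i=0}^n\cO_C(jh^*c_i)\Bigr)^{\otimes t}\otimes\mathcal B_t\to\mathcal B_{2t}$$
is surjective. Therefore $\ell(\gamma^*\fb^{2t})\ge tjd-2tD\cdot C$. Substituting this into Theorem~\ref{thm:key}(2), using $L\cdot C\ge0$, and dividing by $d$, we get
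$$\delta t\bigl(j-4nx\e-2y(c+\e)\bigr)\le2n\e.$$
Neither $\delta$ nor $t$ depends on $\e$. Letting $\e\to0$ gives $j\le2cy$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
We may assume that $\dim W>0$. Apply Theorem~\ref{thm:mult} with $y=0$ and $j=1$ to the countably many positive Cartier multiples $mL$. By generic base change, all the maps $H^0(X,mL)\to H^0(X_w,mL|_{X_w})$ are injective for very general $w$. If a section vanishes on $F=(X_w)_{\mathrm{red}}$, then one of its powers vanishes on $X_w$. That power is zero, and hence so is the section.
\end{proof}

\section{Main theorems}

A normal projective variety $X$ has a maximal rationally chain connected fibration $f:X\dashrightarrow W$ in any characteristic. It is almost holomorphic, it satisfies $f_*\cO_{X^\circ}=\cO_{W^\circ}$, and its fibres are rationally chain connected. Over an uncountable algebraically closed extension of $k$ it satisfies $(\star)$; see \cite[IV.5.2 and IV.5.2.1]{Kol96}. Since $X$ is normal, its general fibres are irreducible. The next theorem contains Theorem~\ref{thm:main}.

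\begin{thm}\label{thm:general}
Let $(X,\Delta)$ be a projective pair with $L=-(K_X+\Delta)$ nef, and let $f:X\dashrightarrow W$ be the maximal rationally chain connected fibration. Suppose that $(X,\Delta)$ is strongly $F$-regular at every point of the generic fibre. Then a general fibre $F$, with its reduced structure, satisfies
$$\kappa(X,L)\le\kappa(F,L|_F)\qquad\text{and}\qquad\nu(X,L)=\nu(F,L|_F).$$
\end{thm}

\begin{proof}
The hypotheses and conclusions are unchanged by an algebraically closed extension of $k$, so we may assume that $k$ is uncountable. We may also assume that $d=\dim W>0$. The strongly $F$-regular locus is open and $f$ is proper over $W^\circ$. After shrinking $W^\circ$, Theorem~\ref{thm:mult} therefore applies, and so does the proof of Theorem~\ref{thm:inj}.

After further shrinking, there is a finite cover $W_1\to W^\circ$ such that the morphism $(X^\circ\times_{W^\circ}W_1)_{\mathrm{red}}\to W_1$ is flat with integral fibres. These are the reduced fibres $F$ of $f$. For each positive Cartier multiple $mL$, we have
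$$h^0(X,mL)\le h^0(F,mL|_F)$$
for very general $F$. By upper semicontinuity, this holds for every fibre over $W_1$. The first assertion follows.

For the second, let $x\ge0$ be an integer with $xL$ Cartier. Apply Theorem~\ref{thm:mult} to $D=t(xL+A)$ and $j=2ct+1$, where $t$ is a positive integer. We obtain
$$h^0(X,D)\le\binom{2ct+d}{d}\operatorname{rank}f_*\cO_{X^\circ}(D).$$
The divisor $xL+A$ is ample. Comparing the leading terms as $t\to\infty$ gives
$$(xL+A)^n\le\binom nd(2c)^d\,(xL+A)^{n-d}\cdot X_w$$
for all $w\in W^\circ$. As polynomials in $x$, the two sides have degrees $\nu(X,L)$ and $\nu(F,L|_F)$, since the cycle $X_w$ is a positive multiple of $F$. Thus $\nu(X,L)\le\nu(F,L|_F)$. The reverse inequality holds because $L$ is nef and $F$ is a component of a complete intersection of ample divisors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rcc}]
We must show that $W$ is a point. In case (1), this follows from \eqref{eq:HM}.

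In case (2), we may assume that $k$ is uncountable. Suppose that $\dim W>0$, and choose a test curve $\gamma_0:C_0\to X$ meeting two different good fibres. These fibres are disjoint, so $X_{\gamma_0}$ contains no curve of the form $\{x\}\times C_0$. Hence $X_{\gamma_0}\to X$ is finite, $A$ is ample on $X_{\gamma_0}$, and $\tau(\gamma_0)>0$. Take $\theta>0$ with $L-\theta A$ nef. For the curves of Remark~\ref{rem:minimal}, Theorem~\ref{thm:key}(1) gives
$$\theta d\,\tau(\gamma_0)\le L\cdot C\le2nd\e.$$
This is impossible for small $\e$.
\end{proof}

In dimension three, the klt condition suffices for the dimension bound.

\begin{cor}\label{cor:three}
Inequality \eqref{eq:HM} holds for every projective klt threefold pair in characteristic $p>5$ with nef anti-log canonical divisor.
\end{cor}

\begin{proof}
If $\dim F\le1$, the local rings of $X$ along the generic fibre are fields or discrete valuation rings. The coefficients of $\Delta$ are less than one, so the pair is strongly $F$-regular there and Theorem~\ref{thm:general} applies. If $\dim F\ge2$, the inequality can fail only when $L$ is big. In that case $X$ is of Fano type, and it is rationally chain connected by~\cite{GNT19}.
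\end{proof}

Equality holds in \eqref{eq:HM} for the product of a projective space and an abelian variety. We close this section with two standard constructions that illustrate the scope of the theorem.

\begin{eg}\label{eg:uniruled}
Let $p>2$, let $E$ be a supersingular elliptic curve, and let $S$ be the Kummer surface of $E\times E$. This surface is unirational~\cite{Shi77}. For a nonzero $2$-torsion point $a$, the map $(x,y)\mapsto(-x+a,y+a)$ induces a fixed-point-free involution $\iota$ of $S$. The quotient $X=(S\times E)/\langle(\iota,-1)\rangle$ is smooth, and $K_X\equiv0$.

Every rational curve in $X$ lifts to $S\times E$, so it is contracted by $X\to E/\{\pm1\}=\mathbb P^1$. The general fibre is $S$. Hence this is the maximal rationally chain connected fibration, and its base is rational. The divisor $-K_{X/\mathbb P^1}$ is not nef, so \cite[Theorem~1.2]{EG19} does not apply. The same is true for $X\times\mathbb P^m$, whose anti-canonical divisor is nef of numerical dimension $m$.
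\end{eg}

\begin{eg}\label{eg:pure}
Let $H$ be an ample line bundle on an abelian variety $W$ of positive dimension. Put $X=\mathbb P(\cO_W\oplus H)$, and let $\Delta$ be the section with normal bundle $H^{-1}$. The pair $(X,\Delta)$ is sharply $F$-pure, and $-(K_X+\Delta)$ is the tautological class, which is nef and big. The maximal rationally chain connected fibration is $X\to W$, so \eqref{eq:HM} fails.
\end{eg}

\section{Questions}

The proof uses $F$-singularities only to construct the map \eqref{eq:anti} with the bound \eqref{eq:N}. We do not have a replacement for this step for general klt pairs. Apart from Corollary~\ref{cor:three} and the cases covered by Theorem~\ref{thm:general}, we leave the following open.

\begin{ques}
Does Theorem~\ref{thm:main} hold for all projective klt pairs in positive characteristic?
\end{ques}

The structure theorem of~\cite{MW} suggests a second problem.

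\begin{ques}
In the situation of Theorem~\ref{thm:main}, can the maximal rationally chain connected fibration be chosen to be a morphism, possibly after a finite quasi-\'etale cover of $X$?
\end{ques}

\end{document}
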